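\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prp}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ss}{\mathscr S}
\newcommand{\X}{\mathscr X}
\newcommand{\B}{\mathcal B}
\newcommand{\mx}{\mathfrak m}
\newcommand{\af}{\mathfrak a}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}
\title[Regular models of arbitrary discriminant]{Regular integral models for Spin Shimura varieties of arbitrary discriminant}
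\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the GSpin Shimura variety of any quadratic lattice of signature $(n,2)$ has a regular integral model with a regular compactification at every prime, including $2$. The level at the prime can be arbitrarily deep. We find local equations for a natural model in terms of Drinfeld level structures on a one-dimensional formal group, and resolve it by blow-ups that involve no choices. We also show that a model which is canonical in the sense of Madapusi Pera exists for some discriminants that are not square-free, but does not exist in general.
\end{abstract}
\maketitle

\section*{Introduction}
Let $(L,Q)$ be a quadratic lattice over $\Z$ of signature $(n,2)$, with $n\geq1$, and let $G=\operatorname{GSpin}(L_\Q)$. The Clifford algebra of $L$ determines a level $K_{\max}=G(\A_f)\cap C(L\otimes\widehat\Z)^\times$, and so a Shimura stack $\Sh_{K_{\max}}$ over $\Q$. Madapusi Pera \cite{MP16} proved that, if $L$ has square-free discriminant, this stack has a regular canonical model with a regular compactification over $\Z[1/2]$. We construct regular models and compactifications without either restriction.

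\begin{thm*}
Let $L$ be arbitrary. Then $\Sh_{K_{\max}}$ has a flat regular model $\Ss^{\reg}$ over $\Z$, depending only on $L$, which has a regular compactification over $\Z_{(p)}$ for every prime $p$. It is a resolution of a normal model $\Ss$ that has the extension property. If $t$ is the dimension of the radical of $Q$ on $L/pL$, then over $\Z_{(p)}$:
\begin{enumerate}
\item $\Ss^{\reg}\to\Ss$ is an isomorphism outside a closed subset of the supersingular locus of dimension at most $t-2$. In particular, $\Ss$ itself is regular if $L^\vee/L$ is cyclic.
\item $\Ss$ is a local complete intersection if $Q(L)\not\subset p\Z$.
\end{enumerate}
\end{thm*}

As in \cite{MP16}, the compactification and the extension property refer to one prime at a time, with auxiliary level away from $p$. The precise statement is (\ref{main}). Replacing $Q$ by $p^mQ$ does not change $G$, and gives levels at $p$ that are cofinal modulo the center. For example, for $p$ odd and any $m$, we get a regular projective model of the Siegel threefold whose level at $p$ consists of the elements of $\operatorname{GSp}_4(\Z_p)$ that are scalar modulo $p^m$.

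The word `canonical' is absent from the theorem, and it has to be. In \cite{MP16} it means that the model is regular, is locally healthy, and has the extension property. We show in (\ref{canonical}) that such a model exists if $p\geq5$ and the $p$-part of $L^\vee/L$ is cyclic of order $p^2$. Thus the theorem of \cite{MP16} holds as stated over $\Z[1/6]$ for cyclic discriminant groups of cube-free order. We also show that no such model exists if $p$ is odd and the $p$-part is cyclic of order $p^4$. We do not classify the lattices for which one exists.

Here is the idea of the proof. Following \cite{MP16}, we embed $L$ in a lattice $\widetilde L$ that is self-dual at $p$, with orthogonal complement $\Lambda$. Our Shimura variety then lies in the locus, over the smooth model $\widetilde\Ss$ for $\widetilde L$, where the Kuga-Satake abelian scheme has a copy of $\Lambda$ among its special endomorphisms. Let $\X$ be the closure of the part of the generic fiber where this copy is primitive.

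Near a closed point of $\widetilde\Ss$ we construct a one-dimensional formal group $\B$, and a homomorphism $\phi$ from special endomorphisms to points of $\B$, such that $x$ deforms exactly where $\phi(x)$ vanishes. Primitivity becomes a Drinfeld condition, which shows that $\X$ is regular at points of finite height. At a supersingular point, the group law converges on the closed unit disc, and $\phi$ extends to the dual of the lattice of special endomorphisms. This lets us compute the tangent cone of $\X$. However deep the level, it is given by equations
\[
Q(\tau)=[\tau,\sigma\tau]=\dots=[\tau,\sigma^{d-1}\tau]=0
\]
on a quadratic space defined over $\F_p$, where $\sigma$ is Frobenius. Blowing up the worst stratum gives singularities of the same kind with smaller $d$, and so $t-1$ blow-ups suffice.

For hyperspecial level, smooth models are due to Kisin and Vasiu, and to Kim and Madapusi Pera at $2$; cf.~\cite{Ki,KMP}. Normal models for maximal lattices are studied in \cite{AGHM,HM1}, and \cite[\S2.2]{HM2} records the cases where they were known to be regular. Pappas and Zachos \cite{PZ} constructed regular models for $p$ odd when the level is the connected stabilizer of a vertex lattice; see \cite{YZZ} for further maximal parahoric levels. For $p$ odd and $\Lambda$ of rank one, the regularity of $\X$ at supersingular points is Zhu's theorem on difference divisors \cite{Zh}, which extends work of Terstiege \cite{Te}. The prototypes for regular models at deep level are those of Drinfeld \cite{Dr} and Katz-Mazur \cite{KM}.

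Several of our tools are borrowed. The pair $(\B,\phi)$ imitates Artin's use of the formal Brauer group of a K3 surface to obstruct line bundles \cite{Ar}, and we build it by Hazewinkel's functional equation method \cite{Ha}. The linear algebra of \S\ref{crystals} comes from the theory of K3 crystals \cite{Og,NO}. The cones above are cones over closures of Deligne-Lusztig varieties, which also appear in the supersingular locus \cite{HP}. The singularities of the height strata themselves were studied by Ogus \cite{Og2}.

\subsection*{Notational conventions}
We fix a prime $p$, and put $k=\overline\F_p$ and $W=W(k)$. Frobenius maps and their lifts are denoted by $\sigma$. We write $[x,y]=Q(x+y)-Q(x)-Q(y)$; \textbf{self-dual} means that this pairing is perfect. A subspace is \textbf{isotropic} if $Q$ vanishes on it. The \textbf{radical} of a quadratic space $V$ is $\rad V=\{x: Q(x)=0,\ [x,V]=0\}$.

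\section{Local models}\label{local}

\subsection{}
Let $V$ be a quadratic space over $\F_p$, possibly degenerate. On $V_k$ consider the forms
\[
q_0(\tau)=Q(\tau),\qquad q_i(\tau)=[\tau,\sigma^i\tau]\quad(i\geq1).
\]
The form $q_i$ has degree $p^i+1$. Let $C(V,d)\subset V_k$ be the cone $q_0=\dots=q_{d-1}=0$. It is the pre-image of $C(V/\rad V,d)$. We say that $(V,d)$ is \textbf{admissible} if $\dim V/\rad V\geq2d$.

\begin{lem}\label{cone}
Suppose that $(V,d)$ is admissible and that $\rad V=0$.
\begin{enumerate}
\item $C(V,d)$ is a reduced complete intersection of codimension $d$. It is normal if $\dim V>2d$.
\item Let $\xi\in C(V,d)(k)$, let $U\subset V$ be the smallest subspace with $\xi\in U_k$, and let $j=\dim U$. If $j\geq d$, then $\xi$ is a smooth point. If $j<d$, then $U$ is isotropic and the tangent cone at $\xi$ is $C(U^\perp,d-j)$.
\end{enumerate}
\end{lem}
\begin{proof}
The vectors $\xi,\dots,\sigma^{j-1}\xi$ are a basis of $U_k$, and $\xi,\dots,\sigma^{d-1}\xi$ span an isotropic subspace. An isotropic subspace meets $V_k^\perp$ trivially. Put $\lambda_i(\tau)=[\tau,\sigma^i\xi]$ for $i\in\Z$. Then, for $1\leq i<d$,
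\[
q_0(\xi+\tau)=\lambda_0+q_0(\tau),\qquad q_i(\xi+\tau)=\lambda_i+\lambda_{-i}^{p^i}+q_i(\tau).
\]
If $j\geq d$, the linear terms are independent. The remaining points lie in finitely many linear spaces of dimension less than $d\leq\dim V-d$. This gives (1), by Serre's criteria.

Suppose that $0<j<d$. The first $j$ equations define a smooth germ with tangent space $U_k^\perp$, on which every $\lambda_i$ vanishes to order at least $2$. There is a relation $\sum_{m=0}^jc_m\sigma^m\xi=0$ with $c_0=1$ and $c_j\neq0$. We can replace the other equations by
\[
\sum_{m=0}^j c_m^{p^i}q_{i+m}(\xi+\tau),\qquad 0\leq i<d-j.
\]
The linear terms cancel, and on our germ this expression is $q_i(\tau)$ plus terms of order greater than $p^i+1$. Since $\rad U^\perp=U$, the pair $(U^\perp,d-j)$ is admissible. By (1), these initial forms are a regular sequence, so they define the tangent cone.
\end{proof}

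\subsection{}\label{hilbert}
In this section, local rings are excellent and equidimensional. For such a ring $(A,\mx)$, set
\[
H_A=\sum_i\dim(\mx^i/\mx^{i+1})T^i,\qquad \chi_A=(1-T)^{\dim A}H_A.
\]
The coefficient of $T$ in $\chi_A$ is the embedding codimension $\delta(A)$. Both $\chi$ and $\delta$ are preserved by regular morphisms, and $\delta$ is upper semicontinuous. We order power series coefficientwise, and use the following results of Bennett, Hironaka and Singh; cf.~\cite{Be} and \cite[Ch.~2, and Theorems 3.2, 3.3]{CJS}. Let $Y\subset\Spec A$ be a regular closed subscheme with generic point $\eta$.
\begin{enumerate}
\item[(a)] $H_A\geq H_{A_\eta}/(1-T)^{\dim Y}$, with equality if and only if $A$ is normally flat along $Y$. Normal flatness holds on a dense open subset of any integral subscheme.
\item[(b)] If $A$ is normally flat along $Y$, its tangent cone is invariant under translation by the tangent space of $Y$. The quotient is the closed fiber of the normal cone.
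\item[(c)] For $z\in\mx$, we have $H_A\leq H_{A/z}/(1-T)$. If equality holds, then $z\notin\mx^2$, and its linear term cuts out the tangent cone of $A/z$ from that of $A$.
\end{enumerate}
If the tangent cone of $A$ is $C(V,d)$, with $(V,d)$ admissible, then $\delta(A)=d$ and $\chi_A$ equals
\[
\chi_d=\prod_{i<d}(1+T+\dots+T^{p^i}).
\]
Note that $\chi_d\leq\chi_{d+1}$.

\begin{defn}\label{type}
A local ring $A$ with residue field $k$ has \textbf{type $0$} if it is regular. It has \textbf{type $d\geq1$} if its tangent cone can be identified with $C(V,d)$, for an admissible $(V,d)$, so that the following holds. For each isotropic $U\supset\rad V$ with $j(U):=\dim U/\rad V<d$, there is a regular closed subscheme $Y_U\subset\Spec A$ such that:
\begin{enumerate}
\item the tangent space of $Y_U$ is $U_k$, and $Y_U\subset Y_{U'}$ whenever $U\subset U'$;
\item at the generic point of $Y_U$ we have $\chi=\chi_{d'}$ for some $d'\geq d-j(U)$.
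\end{enumerate}
\end{defn}

If $A$ has type $d$, then so does its completion.

\begin{prp}\label{blowup}
Suppose that $A$ has type $d\geq1$, and let $Y=Y_{\rad V}$. The blow-up of $\Spec A$ along $Y$ has type less than $d$ at each of its closed points.
\end{prp}
\begin{proof}
Let $N=\dim A$ and $m=\dim Y$. By (\ref{hilbert})(a), $A$ is normally flat along $Y$. So the closed fiber $D$ of the blow-up is the projectivization of $C(V/\rad V,d)$. Let $A'$ be the local ring of the blow-up at a closed point $[\xi]\in D$. In it, $D$ has codimension $m+1$ and is cut out by $z_0,\dots,z_m$, where $z_0$ defines the exceptional divisor and $z_1,\dots,z_m$ lift regular parameters of $Y$.

Let $U\supset\rad V$ be minimal with $\xi\in(U/\rad V)_k$, and let $j=j(U)\geq1$. If $j\geq d$, then $D$ is regular at $[\xi]$, and hence $A'$ is regular.

Suppose that $j<d$. By (\ref{cone}) and (\ref{hilbert})(c), we have $H_{A'}\leq\chi_{d-j}/(1-T)^N$. The strict transform $Y'_U$ of $Y_U$ is regular, with closed fiber $\mathbb P((U/\rad V)_k)$, so it passes through $[\xi]$. Its generic point is unaffected by the blow-up. Therefore (\ref{hilbert})(a) gives the opposite inequality, and equality holds throughout.

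It follows that the tangent cone $C'$ of $A'$ is invariant under the tangent space $T_U$ of $Y'_U$, and that the linear terms of the $z_i$ cut out from $C'$ the tangent cone of $D$. These linear terms are independent on $T_U$. By (\ref{cone}) again,
\[
C'/T_U\simeq C(U^\perp/U,d-j).
\]
So $C'\simeq C(V',d-j)$, where $V'$ is the sum of $U^\perp/U$ and a space with zero form. For isotropic $U'\supset U$ with $j(U')<d$, the strict transform $Y'_{U'}$ is regular and contains $Y'_U$, and its tangent space is the pre-image of $(U'/U)_k$. These subschemes exhibit $A'$ as a ring of type $d-j$.
\end{proof}

\begin{cor}\label{resolve}
Let $\X$ be a flat equidimensional $\Z_{(p)}$-scheme of finite type with regular generic fiber. Suppose that the complete local rings of $\X_W$ at $k$-points have type at most $d$, where $d\geq1$. Then the reduced closed subscheme $\{\delta=d\}$ is regular, and the blow-up along it satisfies the same hypotheses with $d-1$ in place of $d$. Moreover, at a point of type $i\geq1$ with tangent cone $C(V,i)$, the locus $\{\delta=i\}$ has dimension $\dim\rad V$.
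\end{cor}
\begin{proof}
In a ring of type $i$, we have $\delta=i$ along $Y_{\rad V}$. Any other point specializes in the blow-up to a closed point, and so has $\delta<i$ by (\ref{blowup}). Thus $\{\delta=i\}=Y_{\rad V}$. The maps from the complete local rings to $\X$ are regular, so they are compatible with $\delta$, with reduced structures and with blow-ups.
\end{proof}

\section{GSpin Shimura varieties}

From now on $L$ is a quadratic lattice over $\Z_{(p)}$ of signature $(n,2)$, and $t=\dim\rad(L/pL)$. We take $K=K_pK^p$, with $K_p=G(\Q_p)\cap C(L\otimes\Z_p)^\times$ and $K^p$ sufficiently small.

\subsection{}
An \textbf{envelope} of $L$ is a self-dual lattice $\widetilde L$ containing $L$ as a direct summand, such that $\Lambda=L^\perp$ is positive definite. One exists: give $L\oplus\operatorname{Hom}(L,\Z_{(p)})$ the form $Q(x)+\lambda(x)+pQ'(\lambda)$, where $Q'$ is a sufficiently large positive definite form.

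Any two envelopes $L\oplus N_1$ and $L\oplus N_2$ embed in a third. Indeed, extend their forms to $L\oplus N_1\oplus N_2$ using a pairing $N_1\times N_2\to\Z_{(p)}$ that is close, in the real topology, to the one making $\Lambda_1$ and $\Lambda_2$ orthogonal. The complement of $L$ is then positive definite, and we take an envelope of the result.

\subsection{}\label{recall}
Fix an envelope, and let $r=\operatorname{rank}\Lambda$. We recall the theory for $\widetilde L$ from \cite{Ki} and \cite[\S\S4--5]{MP16}; for $p=2$, see \cite{KMP}, \cite[\S4]{AGHM} and \cite[\S6]{HM1}.

The Shimura variety of $\widetilde L$ has a smooth canonical model $\widetilde\Ss$ of relative dimension $n+r$. It is finite over a Siegel moduli scheme, and so carries the Kuga-Satake abelian scheme. The endomorphism crystal of this abelian scheme has a direct summand $\mathbf L$ with a self-dual quadratic form, and Frobenius acts on $\mathbf L[1/p]$ by a semilinear isometry $F$. The Hodge filtration is given by an isotropic line $\mathrm{Fil}^1$, with $\mathrm{Fil}^0=(\mathrm{Fil}^1)^\perp$. We need three facts.
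\begin{enumerate}
\item[(a)] The Kodaira-Spencer map identifies the tangent bundle of $\widetilde\Ss$ with $\operatorname{Hom}(\mathrm{Fil}^1,\mathrm{Fil}^0/\mathrm{Fil}^1)$.
\item[(b)] For any local Frobenius lift, $F(p^{-1}\mathrm{Fil}^1+\mathrm{Fil}^0+p\mathbf L)$ generates $\mathbf L$. At $s\in\widetilde\Ss(k)$ there is an isometry $\mathbf L_s\simeq\widetilde L\otimes W$ under which $F\in\SO(\widetilde L)(W_\Q)\cdot\sigma$.
\item[(c)] Let $L(s)$ be the $\Z_{(p)}$-module of special endomorphisms at $s$, that is, those whose realization lies in $\mathbf L_s$. The locus $Z(x)$ to which $x\in L(s)$ deforms, in the completion of $\widetilde\Ss_W$ at $s$, is cut out by one equation. A lift of $x$ extends over a split square-zero thickening if and only if its parallel transport is orthogonal to $\mathrm{Fil}^1$.
\end{enumerate}
By Dieudonn\'e theory, $L(s)/pL(s)$ injects into $\mathbf L_s/p\mathbf L_s$.

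\subsection{}
Let $Z(\Lambda)=Z_{K^p}(\Lambda)$ be the scheme of \cite[6.12]{MP16}. It parameterizes points of $\widetilde\Ss$ together with an isometric map from $\Lambda$ to the special endomorphisms and a compatible $K^p$-level structure. It is finite and unramified over $\widetilde\Ss$. Its generic fiber is smooth of dimension $n$, and contains $\Sh_K$ as an open and closed subscheme. This is \cite[6.13, 7.1]{MP16}; given (\ref{recall}), the proofs apply to $p=2$ as well.

A point of $Z(\Lambda)_\Q$ is \textbf{primitive} if no element of $\Lambda\smallsetminus p\Lambda$ is divisible by $p$ as an endomorphism there. This can be read off from the $p$-adic Tate module, so it is an open and closed condition, and it holds on $\Sh_K$. Let $\X\subset Z(\Lambda)$ be the Zariski closure of the primitive locus.

Let $\Ss_K$ be the normalization of the closure of $\Sh_K$ in $\X$. It is also the normalization of $\widetilde\Ss$ in $\Sh_K$.

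\begin{lem}\label{independent}
The union of the connected components of $\X$ that meet $\Sh_K$ does not depend on the envelope.
\end{lem}
\begin{proof}
It is enough to compare $\widetilde L$ with an envelope $\widetilde L\perp\Lambda^0$, where $\Lambda^0$ is self-dual. Then $\widetilde\Ss$ is open and closed in the smooth scheme $Z(\Lambda^0)$, and its special endomorphisms are those of the larger model that are orthogonal to $\Lambda^0$; cf.~\cite[7.4, 7.15]{MP16} and \cite[\S6]{HM1}. So $Z(\Lambda)$ is open and closed in $Z(\Lambda\perp\Lambda^0)$, compatibly with $\Sh_K$ and with the primitive loci.
\end{proof}

\subsection{}\label{minimal}
After removing a maximal self-dual summand of $\Lambda$, we can and will assume that $[\Lambda,\Lambda]\subset p\Z_{(p)}$. The spaces $L/pL$ and $\Lambda/p\Lambda$ are orthogonal complements of each other, so they have the same radical. If $t=n+2$, they coincide, and are isotropic of half the dimension of $\widetilde L/p\widetilde L$.

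\section{The crystal at a closed point}\label{crystals}

Fix $s\in\widetilde\Ss(k)$. Let $(R,\mx)$ be the complete local ring of $\widetilde\Ss_W$ at $s$, let $M=\mathbf L_s$ with its Frobenius $F_0$, and let $\overline M=M/pM$.

\subsection{}\label{height}
Write $M=We\oplus M^0\oplus Wf$, where $e$ lifts a generator of the Hodge line, $Q(e)=Q(f)=0$, $[e,f]=1$ and $M^0=\langle e,f\rangle^\perp$. Set
\[
\kappa=pF_0f,\qquad \Phi(m)=F_0(m-[m,e]f),\qquad \kappa_i=\Phi^{i-1}\kappa .
\]
By (\ref{recall})(b), $\kappa\in M$ and $\Phi(M)\subset M$. We use the same letters for reductions modulo $p$. The line $E_1=k\kappa\subset\overline M$ is isotropic, and $\Phi$ induces a bijective semilinear isometry
\[
\gamma:e^\perp/ke\longrightarrow E_1^\perp/E_1 .
\]
Neither $E_1$ nor $\gamma$ depends on the choices made. Put $E_0=0$. As long as $E_i\perp e$, let $E_{i+1}$ be the pre-image of $\gamma(E_i)$. These spaces are isotropic, and $E_i=\langle\kappa_1,\dots,\kappa_i\rangle$.

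The \textbf{height} of $s$ is the least $h$ with $E_h\not\perp e$. If there is none, $s$ is \textbf{supersingular}. These definitions make sense in families over $\widetilde\Ss_{\F_p}$. The supersingular locus is closed, since it is given locally by the equations $[\kappa_i,e]=0$.

Let $\LL=M^{F_0=1}$. If $x\in\LL$, then modulo $p$ we have $x\perp e$, $x\perp E_1$ and $\gamma(x)=x$. By induction, $x$ is orthogonal to every $E_i$.

\begin{lem}\label{finite}
If $s$ has finite height $h$, then $\kappa_1,\dots,\kappa_{h-1}$, together with a basis of $L(s)$, are linearly independent in $e^\perp/ke$.
\end{lem}
\begin{proof}
Let $N$ be the image of $L(s)\otimes k$ in $\overline M$. The space $N+E_{h-1}$ is orthogonal to $E_h$, so it does not contain $e$. It follows that $\dim E_i=i$ for $i\leq h$. It also follows that the pre-images $N_i\subset L(s)\otimes k$ of the $E_i$ satisfy $N_{i+1}=\sigma N_i$ for $0\leq i<h$. Since the $N_i$ increase, they are all equal and $\sigma$-stable. But $N_0$ has no non-zero $\F_p$-rational vector. So $N_{h-1}=0$.
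\end{proof}

\subsection{}\label{ss}
Suppose that $s$ is supersingular. The $E_i$ increase strictly up to the first index $a\geq1$ with $e\in E_a$, and are then constant. Put $E=E_a$. The integer $a$ is the Artin invariant.

The pre-image of $E$ in $M$ is mapped into itself by $F_0$, and hence onto itself. By duality, so is the pre-image of $E^\perp$. Both lattices are therefore spanned by invariants, and they are $p\LL^\vee\otimes W$ and $\LL\otimes W$, respectively. So
\[
V_s=\LL/p\LL^\vee
\]
is a self-dual quadratic space over $\F_p$ of dimension $n+2+r-2a$, and $V_s\otimes k=E^\perp/E$, with $\Phi$ inducing $\sigma$. We write $\bar x\in V_s$ for the image of $x\in\LL$. Since $M$ has slope $0$, the Kuga-Satake variety at $s$ is supersingular.

Each lift of $s$ to $W$ determines an isotropic Hodge line in $M$. We will choose such a lift, call it the \textbf{base point}, and take $e$ to generate its Hodge line.

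\begin{lem}\label{base}
The base point and $f$ can be chosen as follows.
\begin{enumerate}
\item If $s$ has finite height, all of $L(s)$ lifts to the base point.
\item If $s$ is supersingular, then in $\overline M$ we have $\kappa_a\in k^\times e$ and $f\perp E_{a-1}$. In particular, $\Phi^aE=0$.
\end{enumerate}
\end{lem}
\begin{proof}
In case (1), the intersection of the $Z(x)$ is formally smooth over $W$, by (\ref{finite}) and (\ref{recall})(a),(c).

For (2), start with any lift, given by $X_i=0$ in coordinates $X_i$ on $R$. By Taylor's formula, the Hodge line of the lift $X_i=p\alpha_i$ is generated by $e+p\vartheta(\alpha)$ modulo $p^2$, for a map $\vartheta:k^{n+r}\to e^\perp/ke$. If $p$ is odd, $\vartheta$ is the Kodaira-Spencer isomorphism. If $p=2$, the number $2^{|I|}/I!$ is divisible by $4$ for a multi-index $I\neq0$, unless $I$ has a single non-zero entry, equal to a power of $2$. So $\vartheta$ is an additive polynomial map with invertible linear part. In both cases it is surjective.

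Replacing $e$ by $e+pm$ changes $\Phi$ on $E$ by $y\mapsto-\sigma([y,m])\kappa$. We can therefore make $\Phi:E/ke\to E$ any semilinear lift of $\gamma$. Put $e_a=e$, and define $e_i\in E_i$ for $i<a$ by $\gamma(e_i)=e_{i+1}\bmod E_1$. Then $e_i\notin E_{i-1}$, and the lift $e_i\mapsto e_{i+1}$ has the required property. This property does not involve $f$. As $e\notin E_{a-1}$, we can then choose $f$ orthogonal to $E_{a-1}$.
\end{proof}

\subsection{}\label{normalform}
Let $\af\subset R$ be the ideal of the base point, and choose a Frobenius lift $\sigma$ with $\sigma(\af)\subset\af^p$. Extend $F_0$ and $\Phi$ semilinearly to $M_R=M\otimes_WR$. We put the crystal in Faltings's normal form \cite[\S7]{Fa}: there is an isometry $\mathbf L_R\simeq M_R$ lifting the identity of $M$, with $\mathrm{Fil}^1=Re$ and $F=uF_0$, where
\begin{equation}\label{u}
u(m)=m+[m,f]z-\bigl([m,z]+[m,f]Q(z)\bigr)f,
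\end{equation}
and the coordinates of $z\in M^0\otimes\af$ generate $\af$.

Since our base point is prescribed, we recall the argument. Choose a trivialization with $\mathrm{Fil}^1=Re$. Then $F=guF_0$, where $u$ has the shape (\ref{u}), and $g$ stabilizes $Re$ and is trivial modulo $\af^m$ for some $m\geq1$. Changing the trivialization by $g$ replaces $F$ with $u(F_0gF_0^{-1})F_0$. The middle factor is integral, and trivial modulo $\af^{pm}$. Iterating, we reach $g=1$. As $F$ is horizontal, $\nabla e=-dz$ at the base point. So the coordinates of $z$ generate $\af$, by (\ref{recall})(a).

\section{Special endomorphisms and a formal group}

\subsection{}\label{recursion}
Put $\Gamma=L(s)$ if $s$ has finite height, and $\Gamma=\LL^\vee$ if $s$ is supersingular. For $x\in\Gamma$, let $\mathbf x\in M\otimes W_\Q[[z]]$ be the unique $F$-invariant element with constant term $x$, and set $\ell_x=[\mathbf x,e]$. Invariance means that
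\begin{equation}\label{invariant}
u^{-1}\mathbf x=\Phi\mathbf x+p^{-1}\sigma(\ell_x)\kappa .
\end{equation}
In the case of finite height, $\ell_x$ has no constant term, by (\ref{base})(1).

We define vectors $w_i\in M$ for $i\geq1$. In the case of finite height they are all zero. In the supersingular case, choose $\kappa'_i\in M$ with $\kappa'_i\equiv\kappa_i\pmod p$ and $[\kappa'_i,e]=0$, taking $\kappa'_i=0$ for $i>a$. Then put
\[
pw_1=\kappa-\kappa'_1,\qquad pw_i=\Phi\kappa'_{i-1}-\kappa'_i\quad(i\geq2).
\]
In both cases, define $\mu_i\in M_R$ and $v_i=[u\mu_i,e]\in R$ recursively by
\begin{equation}\label{mu}
\mu_1=\kappa-pw_1,\qquad \mu_i=\Phi(u\mu_{i-1})-pw_i+\sum_{0<j<i}\sigma^j(v_{i-j})w_j .
\end{equation}
Put $v_0=p$. By (\ref{height}), the supersingular locus in $\Spec R$ is the zero set of all the $v_i$.

If $s$ is supersingular, induction gives $\mu_i\equiv\kappa'_i$ and $v_i\equiv0$ modulo $\af$ for $i\geq1$. Since $w_j=0$ for $j>a+1$, it follows that $\mu_i$ and $v_i$ tend to $0$ $\af$-adically.

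Consider the additive operator $\Psi=1-p^{-1}\sum_{i\geq1}v_i\sigma^i$.

\begin{lem}\label{integral}
For $x\in\Gamma$, put $\rho_x=\Psi(\ell_x)$ and $\xi_x=\mathbf x-p^{-1}\sum_{i\geq1}\sigma^i(\ell_x)u\mu_i$. Then $\xi_x\in M_R$, $\rho_x=[\xi_x,e]\in R$, and
\begin{equation}\label{xi}
u^{-1}\xi_x=\Phi\xi_x+\sum_{j\geq1}\sigma^j(\rho_x)w_j .
\end{equation}
If $s$ is supersingular, then $[x,e]\in W$, and $x\in\LL$ if and only if $[x,e]\in pW$.
\end{lem}
\begin{proof}
The two identities follow by substituting (\ref{invariant}) and (\ref{mu}). They show that if $\xi_x$ is integral modulo $\af^m$, then it is integral modulo $\af^{pm}$. So we need only check its constant term. For finite height, this is $x$.

If $s$ is supersingular, then $px$ reduces into $E$, so $[x,e]\in W$ and $\Phi^ax\in M$. Iterating (\ref{invariant}) at $z=0$ gives
\[
x=\Phi^ax+p^{-1}\sum_{i=1}^a\sigma^i([x,e])\kappa_i .
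\]
Hence the constant term is integral. As $\kappa_1,\dots,\kappa_a$ are independent modulo $p$, we also get the last assertion.
\end{proof}

\subsection{}\label{group}
We now apply Hazewinkel's method \cite[Ch.~I, \S2]{Ha}. We give the argument, because in the supersingular case we must allow constant terms. Define $\log T=\sum_il_iT^{p^i}$ by
\[
l_0=1,\qquad l_i=p^{-1}\sum_{j=1}^iv_j\sigma^j(l_{i-j})\in p^{-i}R .
\]
In the supersingular case, $l_i\to0$ $\af$-adically. Let $\mathcal N$ be the ideal $(z,T_1,T_2)\subset W[[z,T_1,T_2]]$, filtered by its powers, if $s$ has finite height. Let it be the ring $W[T_1,T_2][[z]]$, filtered by powers of $\af$, if $s$ is supersingular. Put $\sigma T_i=T_i^p$. For $g\in\mathcal N$ we have
\[
\psi(g):=\Psi(\log g)=g+\sum_{j\geq1}v_j\epsilon_j(g),\qquad
\epsilon_j(g)=\frac1p\sum_{m\geq0}\sigma^j(l_m)\bigl(g^{p^{j+m}}-(\sigma^jg)^{p^m}\bigr).
\]
The last bracket is divisible by $p^{m+1}$, so $\epsilon_j(g)\in\mathcal N$. The map $\psi-1$ is a contraction for the filtration, so $\psi$ is a bijection of $\mathcal N$. For the same reason, $\Psi$ and $\log$ are injective on the corresponding series over $W_\Q$.

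We have $\psi(T_i)=T_i$. Hence $\psi^{-1}(T_1+T_2)$ is a group law $\B$ over $R$ with logarithm $\log$, and
\[
\phi(x)=\psi^{-1}(\rho_x)\in R
\]
satisfies $\log\phi(x)=\ell_x$. So $\phi$ is a homomorphism from $\Gamma$ to the points of $\B$. For finite height, these points are as usual elements of the maximal ideal. In the supersingular case, the coefficients of the group law tend to $0$, and we allow all elements of the ring as points.

Multiplication by $p$ satisfies $[p](T)=pT-\sum_jv_j\epsilon_j([p](T))$. Since $[p](T)\equiv pT$ modulo $T^2$, we obtain
\begin{equation}\label{pseries}
[p](T)\equiv v_iT^{p^i}\pmod{v_0,\dots,v_{i-1},T^{p^i+1}} .
\end{equation}

\begin{prp}\label{parameters}
Suppose that $s$ has finite height $h$. Then $v_h$ is a unit, and $v_0,\dots,v_{h-1}$, together with the values of $\phi$ on a basis of $L(s)$, are part of a regular system of parameters of $R$.
\end{prp}
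\begin{proof}
Modulo $\af^2$, we have $v_i\equiv[\kappa_i,e]-[\kappa_i,z]$ and $\phi(x)\equiv\rho_x\equiv-[x,z]$. Now apply (\ref{finite}).
\end{proof}

\subsection{}
Suppose that $s$ is supersingular. We choose coordinates on $R/p$. Put $b_i=[\kappa_i,z]$ for $1\leq i<a$. Using a complement to $E^\perp\cap\overline M{}^0$ in $\overline M{}^0$, write $z=z'+z''$, where $z'$ takes values in $E^\perp$ and the coordinates of $z''$ are linear in the $b_i$. Let $\tau$ be the image of $z'$ in $V_s\otimes R/p$. Then $R/p$ is a power series ring in the $b_i$, the coordinates of $\tau$, and $a-1$ further variables.

Let $\theta_0=p$, and let $\theta_1,\theta_2,\dots\in\af$ be homogeneous lifts of
\[
b_1,\dots,b_{a-1},\ q_0(\tau),\ q_1(\tau),\dots .
\]
Let $I\subset R$ be the ideal generated by all the $\theta_i$.

\begin{prp}\label{expansion}
Suppose that $s$ is supersingular.
\begin{enumerate}
\item $v_i$ is congruent to a unit multiple of $\theta_i$ modulo $\mx I$.
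\item $[p](T)\equiv\sum_{i\geq0}v_iT^{p^i}\pmod{\mx I}$.
\item If $x\in\LL$, then $\phi(x)$ is congruent to a unit multiple of $[\bar x,\tau]$ modulo $I$. If $x\in\LL^\vee\smallsetminus\LL$, then $\phi(x)$ is a unit.
\end{enumerate}
\end{prp}
\begin{proof}
For (1), we use induction on $i\geq1$. Since $v_i,\theta_i\in\af$ and $p\af\subset\mx I$, we can work modulo $(p)+\mx I$. By induction, the terms $\sigma^j(v_{i-j})$ in (\ref{mu}) vanish, and so does $\Phi z''$. Put $\beta_i=[\mu_i,f]$. As $\Phi f=0$, we get
\[
\mu_i\equiv\Phi(\mu_{i-1}+\beta_{i-1}z'),\qquad v_i=[\mu_i,e]-[\mu_i,z]-\beta_iQ(z).
\]
By (\ref{base})(2), we have $\mu_i\equiv\kappa_i$ for $i\leq a$, $\beta_i\equiv0$ for $i<a$, and $\beta_a$ is a unit. So $v_i\equiv-b_i$ for $i<a$, and $v_a\equiv-\beta_aq_0(\tau)$. For $i>a$,
\[
\mu_i\equiv\sum_{m=1}^{i-a}\beta_{i-m}^{p^m}\Phi^mz'\in\mx\cdot E^\perp .
\]
In particular $\beta_i\in\mx$, and
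\[
v_i\equiv-\sum_{m=0}^{i-a}\beta_{i-m}^{p^m}q_m(\tau)\equiv-\beta_a^{p^{i-a}}q_{i-a}(\tau).
\]

For (2), note that $\B$ is additive modulo $\af$. Hence $\epsilon_j([p](T))\equiv-T^{p^j}$ modulo $\mx$.

For (3), the constant terms of $\phi(x)$ and $\rho_x$ are both $[x,e]$, so the second assertion follows from (\ref{integral}). Let $x\in\LL$, and work modulo $(I,\rho_x^p)$, where $z=z'$. By (\ref{xi}), the vector $\mu=u^{-1}\xi_x$ satisfies $\mu=\Phi(\mu+\beta z)$, with $\beta=[\mu,f]$. Its constant term $\mu_0$ lies in $E^\perp$ and lifts $\bar x$. So $\mu=\mu_0+\sum_{m\geq1}\beta^{p^m}\Phi^mz$, and
\[
\rho_x=[\mu,e]-[\mu,z]-\beta Q(z)\equiv-[\bar x,\tau].
\]
Since $\rho_x\in\mx$ and $\phi(x)\equiv\rho_x\pmod I$, this proves (3).
\end{proof}

\subsection{}\label{points}
By a \textbf{point} of $R$ we mean a local $W$-algebra map $\tilde s:R\to\mathcal O$ to the integers of a finite extension of $W_\Q$. The section $\mathbf x$ is horizontal, and it converges on the open unit polydisc by Dwork's trick. If $x\in L(s)$ lifts to $\tilde s$, then $\mathbf x(\tilde s)$ is its de Rham realization, and so $\ell_x(\tilde s)=0$.

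Let $\alpha$ be an equation for $Z(x)$. Apply (\ref{recall})(c) to the thickenings $\mathcal O\oplus N$, for finitely generated $\mathcal O$-modules $N$. We find that a derivation $R\to N$ kills $d\alpha$ if and only if it kills $[\mathbf x(\tilde s),\nabla e]=d\ell_x$. Therefore
\begin{equation}\label{conormal}
\mathcal O\cdot d\alpha=\mathcal O\cdot d\ell_x\quad\text{at every point of }Z(x).
\end{equation}

\begin{thm}\label{match}
For $x\in L(s)$, the locus $Z(x)$ is defined by $\phi(x)=0$.
\end{thm}
\begin{proof}
Write $x=p^my$ with $y\in L(s)\smallsetminus pL(s)$. Put $\phi_j=\phi(p^jy)$, and factor it as $\pi_0\cdots\pi_j$, where $\pi_0=\phi_0$ and $\pi_j$ is the value of $[p](T)/T$ at $\phi_{j-1}$. Then $\pi_j\equiv p\pmod{\pi_i}$ for $i<j$.

We claim that $\pi_j\notin\mx^2$ and $\pi_j\notin pR$. For finite height this follows from (\ref{parameters}) and (\ref{pseries}). Suppose that $s$ is supersingular. If $\bar y\neq0$, the claim for $\pi_0$ follows from (\ref{expansion})(3). If $\bar y=0$, then $\pi_0$ is the value of $[p]$ at the unit $\phi(y/p)$. So, modulo $\mx I$, it is a combination of all the $\theta_i$ with unit coefficients. This suffices, because $\theta_1\notin(p,\theta_2,\theta_3,\dots)+\mx I$. For $j\geq1$, we have $\pi_j\equiv p\pmod{\mx I}$, while modulo $p$ we have $\pi_j\in\phi_{j-1}^{p-1}(v_1+\mx I)$. The claim follows by induction. Thus the $\pi_j$ are pairwise non-associate primes, different from $p$.

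A point is a zero of $\ell_x=p^m\log\phi_0$ exactly when $\phi_0$ is torsion there, that is, when some $\pi_b$ vanishes. Near such a point, $\ell_x$ is a unit multiple of $\pi_b$.

If $p$ divided $\alpha$, then $x$ would extend over $R/p$, and $\ell_x$ would lie in $R$. It would be non-zero and divisible by all the $\pi_j$, which is absurd. So every prime factor of $\alpha$ has a point, and is therefore one of the $\pi_j$. Let $S$ be the finite non-empty set of indices that occur.

Take $b\in S$ and a point where $\pi_b=0$. There $d\pi_b\neq0$, and
\[
d\ell_x=p^{m-b}d\phi_b=p^{m-b}\pi_0\cdots\pi_{b-1}\,d\pi_b\neq0 .
\]
By (\ref{conormal}), $\alpha$ is square-free. Since $\pi_j=p$ at our point for $j>b$, (\ref{conormal}) also gives
\begin{equation}\label{count}
\prod_{j<b,\ j\notin S}|\pi_j/p|=|p|^{\#S-m-1}.
\end{equation}

A non-zero torsion point of $\B$ has absolute value at least $|p|$. The inequality is strict if $s$ is supersingular, as then all coefficients of $[p]$ lie in $\mx$. So $|\pi_j|>|\phi_j|\geq|p|$ for $0<j<b$. In the supersingular case we also have $|\pi_0|>|p|$ if $b>0$.

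First take $m=0$. If $s$ is supersingular, (\ref{count}) forces $S=\{0\}$. If $s$ has finite height, then $0\in S$, because the base point lies on $Z(y)$ and $\phi_0$ vanishes there. Since $Z(y)\subset Z(x)$, we have $0\in S$ for every $m$. Now (\ref{count}) with $b=0$ gives $\#S=m+1$. With $b=\max S$, it shows that $S$ has no gaps. Hence $\alpha$ is a unit multiple of $\phi_m$.
\end{proof}

\section{Primitive cycles}

\subsection{}\label{equations}
Fix a point of $Z(\Lambda)(k)$ over $s$, so that $\Lambda\subset L(s)$. By (\ref{match}), the complete local ring of $Z(\Lambda)_W$ there is $R/(\phi(\Lambda))$. Let
\[
c=\dim\ker(\Lambda/p\Lambda\to\Gamma/p\Gamma).
\]
Choose a basis $x_1,\dots,x_r$ of $\Lambda$ with $x_i=py_i$ and $y_i\in\Gamma$ for $i\leq c$. In the case of finite height, we also arrange that $x_i=p^{m_i}x'_i$, where the $x'_i$ are part of a basis of $L(s)$. For $0\leq i<c$, put
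\[
P_i(T)=\prod_{0\leq n_1,\dots,n_i<p}\bigl(T-\phi(n_1y_1+\dots+n_iy_i)\bigr).
\]
Divide $[p](T)$ by $P_i(T)$ with remainder, and let $g_i\in R$ be the value of the quotient at $\phi(y_{i+1})$. Set
\[
J=\bigl(g_0,\dots,g_{c-1},\phi(x_{c+1}),\dots,\phi(x_r)\bigr).
\]

\begin{lem}\label{generic}
The points of $R/J$ are exactly the primitive points of $R/(\phi(\Lambda))$.
\end{lem}
\begin{proof}
At any point, the roots of $[p](T)$ are simple, as one sees by translating them to $0$. By induction on $i$, the elements $g_0,\dots,g_{i-1}$ vanish if and only if $\phi(y_1),\dots,\phi(y_i)$ are $\F_p$-independent points of order $p$. Indeed, when this holds, $P_i$ divides $[p]$, and the roots of the quotient are the remaining $p$-torsion points.

So $J$ vanishes if and only if $\phi(\Lambda)$ vanishes and $\phi(y)$ does not, for each $y\in(p^{-1}\Lambda\cap\Gamma)\smallsetminus\Lambda$. If such a $y$ is not in $L(s)$, then it is not in $\LL$, and $\phi(y)$ is a unit. We conclude by (\ref{match}).
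\end{proof}

\subsection{}\label{numerics}
Suppose that $s$ is supersingular. Let $\overline\Lambda\subset V_s$ be the image of $\Lambda$, of dimension $r-c$, and put $d=c-a$. The kernel of $\Lambda/p\Lambda\to\overline\Lambda$ lies in the radical, and $\rad\overline\Lambda{}^\perp=\rad\overline\Lambda$. Hence
\begin{equation}\label{dims}
\dim\rad\overline\Lambda{}^\perp=t-c,\qquad \dim\overline\Lambda{}^\perp/\rad\overline\Lambda{}^\perp=n+2-t+2d .
\end{equation}
In particular $d\leq t-1$. Let $V$ be the sum of $\overline\Lambda{}^\perp$ and $\F_p^{a-1}$, with the zero form on the latter. If $d\geq1$, then $(V,d)$ is admissible and $\dim\rad V=t-1-d$.

For an isotropic subspace $U\subset\overline\Lambda{}^\perp$, let $Y_U\subset\Spec R$ be defined by
\[
p=b_1=\dots=b_{a-1}=0,\qquad\tau\in U_k.
\]
It is regular of dimension $a-1+\dim U$. By (\ref{expansion}), the supersingular locus of $\Spec R/(\phi(\Lambda))$ is the union of the $Y_U$.

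\begin{lem}\label{dimension}
The special fiber of $Z(\Lambda)$ has dimension at most $n$.
\end{lem}
\begin{proof}
At a point of height $h$, cut the special fiber by $v_1,\dots,v_{h-1}$. By (\ref{pseries}), we get the zero set of $v_0,\dots,v_{h-1},\phi(x'_1),\dots,\phi(x'_r)$, which has dimension $n+1-h$. So the bound holds on the open locus of finite height.

It remains to bound $\dim Y_U$. By (\ref{dims}), it is at most $\lfloor(n+t)/2\rfloor$. We must therefore exclude the case $t=n+2$, $a+\dim U=n+2$.

In that case, by (\ref{minimal}), the pre-image $N\subset E^\perp$ of $U_k$ is isotropic of half the dimension of $\overline M$. Such subspaces form two families, and both are defined over $\F_p$ in $\widetilde L/p\widetilde L$. Let $g$ be the semilinear isometry of $M$ that equals $p^{-1}F_0$, $F_0$ and $pF_0$ on $We$, $M^0$ and $Wf$, respectively. By (\ref{recall})(b), it preserves each family. Write $N=ke\oplus N^0$ with $N^0\subset\overline M{}^0$. Then $g(kf\oplus N^0)=k\kappa+\Phi N^0=N$. But $kf\oplus N^0$ meets $N$ in a hyperplane, and so lies in the other family. This is a contradiction.
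\end{proof}

\begin{thm}\label{structure}
The chosen point lies on $\X$ if and only if $J\neq R$, and the complete local ring of $\X_W$ there is then $R/J$. This ring is regular if $s$ has finite height, or if $s$ is supersingular and $d\leq0$. Otherwise it is a complete intersection of type $d$, with tangent cone $C(V,d)$.
\end{thm}
\begin{proof}
We first describe $R/J$. Suppose that $s$ has height $h$. Modulo $\phi(x'_1),\dots,\phi(x'_c)$, we have $P_i=T^{p^i}$, and $g_i$ is the coefficient of $T^{p^i}$ in $[p](T)$. So, by (\ref{pseries}),
\[
J+\bigl(\phi(x'_1),\dots,\phi(x'_c)\bigr)=\bigl(v_0,\dots,v_{c-1},\phi(x'_1),\dots,\phi(x'_r)\bigr).
\]
By (\ref{parameters}), $J=R$ if $c>h$. Otherwise, the $r$ generators of $J$ are part of a regular system of parameters.

Suppose that $s$ is supersingular. By (\ref{expansion}), $g_i$ is a unit multiple of $\theta_i$ modulo $\mx I+(\theta_j:j>i)$. Applying an invertible matrix, we can replace the $g_i$ by elements
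\[
g'_i\equiv\theta_i\pmod{(\theta_j:j\geq c)},\qquad 0\leq i<c .
\]
Modulo $\theta_0,\dots,\theta_{a-1}$, the linear terms of $\phi(x_{c+1}),\dots,\phi(x_r)$ are a basis of the space of forms $[\overline\Lambda,\tau]$. So if $c\leq a$, all the linear terms are independent. If $c>a$, then $\theta_j$ has larger degree than $\theta_i$ whenever $i<c\leq j$. The initial forms of our generators then generate the ideal
\[
\bigl(p,\ b_1,\dots,b_{a-1},\ [\overline\Lambda,\tau],\ q_0,\dots,q_{d-1}\bigr).
\]
They are a regular sequence by (\ref{cone}), and so the tangent cone is $C(V,d)$.

In every case, $R/J$ is zero or a reduced complete intersection of dimension $n+1$. We show that it is flat over $W$, by induction on $r$. First we check that $\phi(\Lambda)\subset J$. This is clear if $c=0$. Otherwise, apply the inductive hypothesis to the summand $\langle x_1,\dots,x_{c-1}\rangle$ and its orthogonal complement in $\widetilde L$. The ring $R/(g_0,\dots,g_{c-2})$ is reduced and flat, so identities in it can be checked at points. Hence, in this ring, $\phi(x_1),\dots,\phi(x_{c-1})$ vanish and $P_{c-1}$ divides $[p]$. It follows that $\phi(x_c)=[p](\phi(y_c))$ lies in $J$ as well.

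Now (\ref{dimension}) shows that $p$ is not a zero divisor in $R/J$. The completion of $\X_W$ is also a reduced flat quotient of $R$, and by (\ref{generic}) it has the same points. So the two rings are equal.

It remains to verify (\ref{type}) when $d\geq1$. We use the $Y_U$ with $U\supset\rad\overline\Lambda{}^\perp$. Let $j=\dim U/\rad\overline\Lambda{}^\perp$, and let $\mathfrak p$ be the ideal of $Y_U$. Writing $\tau$ as a vector of $U_k$ plus a vector with coordinates in $\mathfrak p$, we see that every $q_m(\tau)$ lies in $([U,\tau])+\mathfrak p^2$. Therefore
\[
J\subset I+([\overline\Lambda,\tau])\subset\bigl(p,b_1,\dots,b_{a-1},[U+\overline\Lambda,\tau]\bigr)+\mathfrak p^2\subset\mathfrak p .
\]
So $Y_U\subset\Spec R/J$, and condition (1) of (\ref{type}) holds. Since $U\cap\overline\Lambda=\rad\overline\Lambda{}^\perp$, the image of $J$ in $\mathfrak p/\mathfrak p^2$ has rank at most $a+(r-c)+j=r-(d-j)$. As $J$ has height $r$, this gives $\delta\geq d-j$ at $\mathfrak p$.

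Finally, we know the tangent cones of $\X_W$ at all $k$-points, so $\chi=\chi_\delta$ at those points. By generic normal flatness, the same holds at every point of the special fiber, and hence at $\mathfrak p$. This is condition (2).
\end{proof}

\section{Regular integral models}

\subsection{}
By (\ref{structure}), we can apply (\ref{resolve}) to $\X$. Blow up the locus $\{\delta=d\}$ successively for $d=t-1,\dots,1$. The result is flat and regular. Let $\Ss_K^{\reg}$ be the closure of $\Sh_K$ in it; this is a union of connected components.

Recall from \cite[\S\S2, 4]{MP16} that a regular local ring of mixed characteristic is \textbf{quasi-healthy} if abelian schemes over its punctured spectrum extend over it. A regular, faithfully flat $\Z_{(p)}$-scheme $T$ is \textbf{locally healthy} if its complete local rings of residue characteristic $p$ and dimension at least $2$ are quasi-healthy. A model has the \textbf{extension property} if every map to it from the generic fiber of such a $T$ extends over $T$.

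\begin{thm}\label{main}
Let $L$ and $p$ be arbitrary.
\begin{enumerate}
\item $\Ss_K^{\reg}$ is a flat regular model of $\Sh_K$ over $\Z_{(p)}$. Both $\Ss_K^{\reg}$ and $\Ss_K$ are independent of the envelope. As $K^p$ varies, they form towers with finite \'etale transition maps and an action of $G(\A_f^p)$.
\item $\Ss_{K_p}=\varprojlim_{K^p}\Ss_K$ has the extension property.
\item There is a projective morphism $\Ss_K^{\reg}\to\Ss_K$ that is an isomorphism outside a closed subset of the supersingular locus of dimension at most $t-2$. In particular, $\Ss_K$ is regular if $t\leq1$.
\item $\Ss_K$ is a local complete intersection if $t\leq n+1$.
\item $\Ss_K^{\reg}$ is the complement of a relative Cartier divisor with normal crossings in a flat, regular, projective $\Z_{(p)}$-scheme.
\end{enumerate}
\end{thm}
\begin{proof}
The schemes $Z_{K^p}(\Lambda)$ form such a tower, and our blow-ups commute with \'etale base change. Together with (\ref{independent}), this gives (1).

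For (2), we use the usual argument. Let $T$ be locally healthy. A map from $T_\Q$ to the tower gives an abelian scheme with trivial prime-to-$p$ monodromy. By the N\'eron-Ogg-Shafarevich criterion it extends in codimension $1$, and hence over $T$. Its polarization and level structure extend too. The resulting map to the Siegel scheme lifts to each $\Ss_K$, since $\Ss_K$ is finite over that scheme and $T$ is normal.

For (3), the morphism exists because $\Ss_K^{\reg}$ is normal. It is an isomorphism over the regular locus of $\X$. The singular locus of $\X$ is supersingular, and its strata $\{\delta=d\}$ have dimension $t-1-d$, by (\ref{resolve}) and (\ref{numerics}).

If $t\leq n+1$, then by (\ref{dims}) and (\ref{cone}) all the tangent cones in (\ref{structure}) are normal. So $\X$ is normal, and $\Ss_K$ is open in it. This gives (4).

For (5), we use \cite[Theorem 1 and \S4.1]{MP19}, which applies at any level to the normalization of a Siegel model in a Shimura variety of Hodge type. For a suitable smooth projective cone decomposition, it gives a projective toroidal compactification $\overline\Ss_K$ whose boundary is a relative Cartier divisor. At a geometric point of the boundary, the complete local ring has the form $B[[X_1,\dots,X_m]]$, with boundary $X_1\cdots X_m=0$.

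Supersingular abelian varieties have potentially good reduction. So the supersingular locus of $\Ss_K$ is proper, and hence closed in $\overline\Ss_K$. If some $B$ as above were not regular, then $\mx_B[[X_1,\dots,X_m]]$ would give a singular point of $\Ss_K$ specializing to the boundary. This contradicts (3). So $\overline\Ss_K$ is regular along the boundary, and we glue $\Ss_K^{\reg}$ to the complement of the supersingular locus in $\overline\Ss_K$. The result is projective over $\overline\Ss_K$, because $\Ss_K^{\reg}\to\Ss_K$ has a relatively ample divisor supported over the supersingular locus.
\end{proof}

Taking quotient stacks, we get models of $\Sh_{K_{\max}}$ over every $\Z_{(p)}$. For almost all $p$ they are the smooth canonical models, so they glue to models over $\Z$ as in \cite[\S9.1]{HM1}. This proves the theorem of the introduction.

It remains to compare with the \textbf{integral canonical models} of \cite[4.3]{MP16}: those that are regular, are locally healthy, and have the extension property. As usual, a model of $\Sh_{K_p}$ means the limit of a $G(\A_f^p)$-equivariant finite \'etale tower of flat separated models of finite type.

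\begin{prp}\label{canonical}
Suppose that $p$ is odd and that $L^\vee/L$ is cyclic of order $p^{2j}$.
\begin{enumerate}
\item If $j=1$ and $p\geq5$, then $\Ss_{K_p}$ is an integral canonical model.
\item If $j\geq2$, then $\Sh_{K_p}$ has no integral canonical model.
\end{enumerate}
\end{prp}
\begin{proof}
Here $t=r=1$, and $\Lambda$ is generated by $p^jy$, with $Q(y)$ a unit. Suppose that $y\in L(s)$ at some point. By (\ref{parameters}) and (\ref{expansion}), $\phi(y)$ is then a regular parameter of $R/p$, and $v_1$ has order at most $2$ in $R/(p,\phi(y))$.

For (1), we need only prove local healthiness. A regular ring $W[[X_1,\dots,X_m]]/(g)$ is quasi-healthy if
\[
g\bmod p\ \notin\ (X_1^p,\dots,X_m^p)+(X_1,\dots,X_m)^{2p-2}.
\]
This criterion holds for any residue field and is stable under generization; cf.~\cite[Theorem 3]{VZ} and \cite[\S\S1, 3]{GV}. So we check it for $R/J$. If $c=0$, this ring is formally smooth. If $c=1$, then $J$ is generated by the value $g_0$ of $[p](T)/T$ at $\phi(y)$. If $y\notin L(s)$, then $\phi(y)$ is a unit, and $g_0\bmod p$ has order at most $2$, by (\ref{expansion}). If $y\in L(s)$, then
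\[
g_0\equiv v_1\phi(y)^{p-1}\pmod{p,\phi(y)^p}.
\]
This contains a monomial of degree at most $p+1\leq2p-3$, with all exponents less than $p$.

For (2), note that $\SO(\widetilde L)(\Z_p)$ is transitive on primitive vectors of a given norm. By complex uniformization, the primitive locus is therefore exactly $\Sh_K$, and $\X=\Ss_K$. Since $\widetilde L\otimes\Z_p$ represents $Q(y)$, the locus in $Z(\Lambda)$ where $y$ is an endomorphism has non-empty generic fiber. It contains CM points, so it has a $k$-point. By the first paragraph, it has one of height $1$.

At such a point, $\B$ is the formal multiplicative group, and (\ref{structure}) gives $R/J\simeq W[\zeta][[X_1,\dots,X_n]]$, with $\zeta$ a root of unity of order $p^j$. So there is an open subset $\mathcal U\subset\Ss_K$, meeting the special fiber, that has an \'etale cover which is smooth over $\Z_{(p)}[\zeta]$.

Suppose that $\Ss'$ is an integral canonical model. By (\ref{main})(2), there is a birational morphism $\Ss'_K\to\Ss_K$. Apply the extension property of $\Ss'$ to the discrete valuation rings at the generic points of the special fiber of $\Ss_{K_p}$. We find that this morphism has a section near the generic points of the special fiber of $\Ss_K$. After shrinking $\mathcal U$, we can thus view it as an open subset of $\Ss'_K$.

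The tower contains all roots of unity of order prime to $p$. So $\Ss'$ has a two-dimensional complete local ring $A$ with a finite Galois \'etale extension $A'$ that is faithfully flat over $W[\zeta][[X]]$. By assumption, $A$ is quasi-healthy. So is $A'$, since an abelian scheme over its punctured spectrum is a direct factor of the pull-back of its Weil restriction. By faithfully flat descent, $W[\zeta][[X]]$ is quasi-healthy. But $W[\zeta]$ has ramification index at least $p$, and then $W[\zeta][[X]]$ is not quasi-healthy, by \cite[Theorem 28(i)]{VZ}.
\end{proof}

\end{document}
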